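\documentclass[reqno,11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remk}{Remark}
\newtheorem{problem}{Problem}

\begin{document}

\title{Classical quotients of Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Higman conjectured, and Everitt proved, that a Fuchsian group maps onto all but finitely many alternating groups. We show that it also maps onto every finite simple classical group of sufficiently large rank, over every finite field. Both conclusions hold for any group with a finite index subgroup of deficiency at least two. As an application, we prove the conjecture of Garion and Penegini that classical groups of large rank have Beauville structures of any two prescribed hyperbolic types.
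\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Fuchsian group is a finitely generated non-elementary discrete group of isometries of the hyperbolic plane. Confirming a conjecture of Higman, Everitt \cite{Ev} proved that an orientation-preserving Fuchsian group maps onto every alternating group of large enough degree. A probabilistic proof was later found by Liebeck and Shalev \cite{LS04}. Our first result is the corresponding statement for the classical groups.

\begin{theorem}\label{th:fuchsian}
Let $\Gamma$ be a Fuchsian group. There is an integer $f(\Gamma)$ such that every finite simple classical group of rank at least $f(\Gamma)$ is a quotient of $\Gamma$.
\end{theorem}

The bound does not depend on the field, and the characteristic may divide the orders of the torsion elements of $\Gamma$. Liebeck and Shalev \cite{LS05} conjectured that a random homomorphism from $\Gamma$ to a simple classical group $G$ of large enough rank is onto with probability tending to $1$ as $|G|\to\infty$. Theorem \ref{th:fuchsian} gives the existence of the epimorphisms predicted by this conjecture. We do not prove the assertion about probabilities. The closest earlier results known to us are the following.

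\smallskip
(i) Lucchini, Tamburini and Wilson \cite{LTW} prove that $\SL_n(q)$ is a Hurwitz group, that is, a quotient of the $(2,3,7)$ triangle group, for all $n\ge 287$ and all $q$. Lucchini and Tamburini \cite{LT} treat several other families of classical groups of large rank.

\smallskip
(ii) Liebeck and Shalev \cite{LS02} prove random generation of classical groups of large rank by two elements of given prime orders, not both $2$. This deals with free products of two groups of prime order.

\smallskip
(iii) The same authors \cite{LS05} prove their conjecture for oriented groups of genus at least $2$ and non-oriented groups of genus at least $3$.

\smallskip
(iv) Larsen, Lubotzky and Marion \cite{LLM} use deformation theory to show that a hyperbolic triangle group has infinitely many simple quotients of a given Lie type, for most types.

\smallskip
(v) Liebeck, Shalev and Tiep \cite{LST} obtain random generation results for many Fuchsian groups of small genus, under restrictions on the group and on the field.

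\smallskip
Our proof uses very little about Fuchsian groups. Say that a group has \emph{deficiency at least two} if it has a finite presentation with at least two more generators than relators. Baumslag and Pride \cite{BP} showed that some finite index subgroup of such a group maps onto a nonabelian free group. The next theorem provides simple quotients of the whole group, and of all its finite extensions.

\begin{theorem}\label{th:deficiency}
Let $\Gamma$ be a group with a finite index subgroup of deficiency at least two. Then, for all sufficiently large $n$ and all prime powers $q$, each of the groups
\[
\Alt(n),\quad \SL_n(q),\quad \SU_n(q),\quad \Sp_{2n}(q),\quad \Omega_{2n+1}(q),\quad \Omega^{+}_{2n}(q),\quad \Omega^{-}_{2n}(q)
\]
is a quotient of $\Gamma$.
\end{theorem}

All these quotients are derived from a single infinite one. We call a group \emph{crystallographic} if it is finitely generated, infinite and virtually abelian, and has no nontrivial finite normal subgroup. Wreath products are always restricted and regular.

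\begin{theorem}\label{th:wreath}
Let $\Gamma$ be a group with a finite index subgroup of deficiency at least two. Then $\Gamma$ maps onto $\PSL_2(2^r)\wr Q$ for some prime $r\ge5$ and some crystallographic group $Q$.
\end{theorem}

One step in the proof of Theorem \ref{th:wreath} resembles the method of Tong-Viet's paper \cite{TV} on Thompson's solvability criterion. That method has two parts. In a minimal simple group, one takes an element $x$ with a unique maximal overgroup, so that $x$ generates the group together with any element outside this overgroup. One then places elements in the coordinates of a direct power, and uses projections to recover properties that are unaffected by conjugation. The second device also appears in \cite{DGHP}.

We start from a homomorphism of $\Gamma$ into the virtually solvable group $\ZZ\wr Q$, and substitute two elements $x,y\in\PSL_2(2^r)$ of distinct prime orders into its coordinates. We have no control over the conjugates of $x$ and $y$ that then appear in a given coordinate. With $x$ chosen as in \cite{TV}, and with no conjugate of $y$ in its maximal overgroup, no such control is needed.

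\begin{remk}
The other ingredients have the following origins.

\smallskip
(i) A homomorphism from a finitely presented group to a wreath product lifts to a truncated presentation of the wreath product. This idea goes back to G.~Baumslag \cite{Ba}; see also \cite{Co,CK}.

\smallskip
(ii) Isolating one coordinate of a wreath product by a commutator is a device of B.\,H.~Neumann and H.~Neumann \cite{NN}.

\smallskip
(iii) Joining copies of a few permutation representations of coprime degrees is the strategy of Higman, Conder \cite{Con} and Everitt \cite{Ev}. Permutation matrices are combined with matrices of small support in \cite{LTW,LT}.
\end{remk}

We now turn to applications. For elements $x,y$ of a finite group $G$, let $\Sigma(x,y)$ be the union of all conjugates of $\la x\ra$, $\la y\ra$ and $\la xy\ra$. An \emph{unmixed Beauville structure} for $G$ consists of two generating pairs $(x_1,y_1)$ and $(x_2,y_2)$ with $\Sigma(x_1,y_1)\cap\Sigma(x_2,y_2)=\{1\}$. It defines a rigid complex surface, the quotient of a product of two curves by a free action of $G$. The \emph{type} of a pair $(x,y)$ is the triple of orders $(|x|,|y|,|xy|)$, and a triple $(a,b,c)$ of positive integers is \emph{hyperbolic} if $1/a+1/b+1/c<1$.

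Every nonabelian finite simple group other than $\Alt(5)$ has such a structure \cite{FMP,GM}; see \cite{GLL} for the groups of large order. In these results the types depend on the group. Garion and Penegini \cite{GP} showed that any two hyperbolic types occur in all large alternating groups, and they conjectured the following statement \cite[Section 1]{GP}.

\begin{theorem}\label{th:beauville}
Let $\tau_1$ and $\tau_2$ be hyperbolic triples. Every finite simple classical group of sufficiently large rank has an unmixed Beauville structure whose two pairs have types $\tau_1$ and $\tau_2$.
\end{theorem}

The case $\tau_1=\tau_2=(2,3,7)$ is worth stating separately.

\begin{corol}\label{cor:hurwitz}
Every finite simple classical group of sufficiently large rank is a Hurwitz group, and has an unmixed Beauville structure in which both pairs have type $(2,3,7)$.
\end{corol}

Theorem \ref{th:deficiency} also applies to many groups that are not Fuchsian.

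\begin{corol}\label{cor:presentations}
The conclusion of Theorem \ref{th:deficiency} holds for the following groups.
\begin{itemize}
\item[\rm(i)] The one-relator groups $\la x_1,\dots,x_k\mid w^m\ra$ with $k\ge2$, $m\ge2$ and $w\ne1$.
\item[\rm(ii)] The generalized triangle groups $\la x,y\mid x^a,y^b,w^c\ra$, where $(a,b,c)$ is hyperbolic and $w$ is not conjugate into a factor of the free product $\la x\mid x^a\ra*\la y\mid y^b\ra$.
\end{itemize}
\end{corol}

None of these results depends on the classification of finite simple groups.

Section \ref{sec:wreath} contains the proof of Theorem \ref{th:wreath}, and Section \ref{sec:classical} those of Theorems \ref{th:fuchsian} and \ref{th:deficiency}. Theorem \ref{th:beauville} and the corollaries are deduced in Section \ref{sec:applications}. In Section \ref{sec:number} we show that each of our simple quotients arises from many different normal subgroups.

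\section{Wreath product quotients}\label{sec:wreath}

Groups act on the right, and $x^g=g^{-1}xg$. The base group of $P\wr Q$ consists of the finitely supported functions $Q\to P$. We identify $P$ with the functions supported at $1$. For $b$ in the base group and $v\in Q$ we have $\supp(b^v)=\supp(b)v$.

Let $\NN(\Gamma)$ be the set of normal subgroups $N$ of $\Gamma$ for which $\Gamma/N$ is crystallographic. We prove Theorem \ref{th:wreath} in the following more precise form.

\begin{thm}\label{th:wreath2}
Let $\Gamma$ have a finite index subgroup of deficiency at least two. Then $\NN(\Gamma)$ is nonempty. Given $N_1\in\NN(\Gamma)$, there exist $N\in\NN(\Gamma)$ with $N\le N_1$ and a prime $r\ge5$ such that, with $Q=\Gamma/N$ and $T=\PSL_2(2^r)$, the natural map $\Gamma\to Q$ lifts to epimorphisms
\[
\Gamma\to T\wr Q\qquad\text{and}\qquad \Gamma\to (T*T*T)\wr Q .
\]
\end{thm}

The proof needs five lemmas. The first is standard.

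\begin{lem}\label{lem:cryst}
A crystallographic group $Q$ has a free abelian normal subgroup $A$ of finite index with $C_Q(A)=A$. The centralizer of a nontrivial element of finite order has infinite index in $Q$.
\end{lem}

\begin{proof}
Let $A$ be the centralizer of an abelian normal subgroup of finite index. The center of $A$ has finite index, so $[A,A]$ is finite by Schur's theorem. Being normal in $Q$, it is trivial. For the same reason the torsion subgroup of $A$ is trivial, and clearly $C_Q(A)=A$. An element $g\neq1$ of finite order lies outside $A$. Hence $A/C_A(g)\cong[A,g]$ is a nontrivial torsion-free group.
\end{proof}

For groups $P,Q$ and a finite subset $E\subseteq Q\setminus\{1\}$, put
\[
W_E(P,Q)=(P*Q)/K_E,
\]
where $K_E$ is the normal closure of the subgroups $[P,P^e]$ with $e\in E$. A homomorphism from $W_E(P,Q)$ to a group is thus a pair of homomorphisms from $P$ and $Q$ such that the image of $P$ commutes with its conjugates under the images of the elements of $E$. The kernel of the natural map $P*Q\to P\wr Q$ is the directed union of the subgroups $K_E$. Below, ``for all large $E$'' means for all $E$ containing some fixed finite set.

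\begin{lem}\label{lem:lift}
Let $\Gamma$ be finitely presented, let $P$ and $Q$ be finitely generated, and let $\varphi:\Gamma\to P\wr Q$ be a homomorphism. For all large $E$ there are lifts $\varphi_E:\Gamma\to W_E(P,Q)$ of $\varphi$ with the following properties.
\begin{itemize}
\item[\rm(1)] If $g\in\Gamma$ and $w\in P*Q$ maps to $\varphi(g)$, then $\varphi_E(g)=wK_E$ for all large $E$.
\item[\rm(2)] If $\varphi$ is onto, then $\varphi_E$ is onto for all large $E$.
\end{itemize}
\end{lem}

\begin{proof}
Fix a finite presentation of $\Gamma$, and choose preimages in $P*Q$ of the images of its generators. Each relator, evaluated at these preimages, lies in some $K_E$. So the preimages define $\varphi_E$ for all large $E$. For (1), write $g$ as a word in the generators. Its value at the chosen preimages differs from $w$ by an element of some $K_E$. For (2), apply (1) to each member $w$ of a finite generating set of $P*Q$.
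\end{proof}

A \emph{derivation} from a group to a right module is a map $d$ satisfying $d(gh)=d(g)h+d(h)$. If $g\mapsto\bar g$ is a homomorphism $\Gamma\to Q$ and $D:\Gamma\to\ZZ Q$ is a derivation, then $g\mapsto(\bar g,D(g))$ is a homomorphism from $\Gamma$ to $Q\ltimes\ZZ Q=\ZZ\wr Q$.

\begin{lem}\label{lem:derivation}
Let $\Gamma$ have a finite index subgroup of deficiency at least two. Then $\NN(\Gamma)$ is nonempty, and every $N_1\in\NN(\Gamma)$ contains some $N\in\NN(\Gamma)$ for which there is a derivation $D:\Gamma\to\ZZ[\Gamma/N]$ that does not vanish on $N$.
\end{lem}

\begin{proof}
If a group has a presentation with $k$ generators and $l$ relators, then a subgroup of index $j$ has one with $j(k-1)+1$ generators and $jl$ relators. So deficiency at least two passes to subgroups of finite index, and $\Gamma$ has a normal subgroup $\Lambda$ of finite index with this property. The group $\Gamma/[\Lambda,\Lambda]$ is infinite and virtually abelian. Its quotient by its largest finite normal subgroup is crystallographic, so $\NN(\Gamma)\neq\emptyset$.

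Among the members of $\NN(\Gamma)$ contained in $N_1$, choose $N$ with $|N:N\cap\Lambda|$ minimal. Put $Q=\Gamma/N$ and $N_0=N\cap\Lambda$. Replace $\Lambda$ by its intersection with the preimage of a free abelian normal subgroup of finite index in $Q$. This does not change $N_0$, and now the image $A$ of $\Lambda$ in $Q$ is a nontrivial free abelian group.

\smallskip
(1) \emph{There is a derivation $d:\Lambda\to\ZZ A$ that does not vanish on $N_0$.}
The ring $\ZZ A$ is a commutative domain. A derivation $\Lambda\to\ZZ A$ is specified by its values on the generators, subject to one $\ZZ A$-linear equation for each relator. So these derivations form a module of rank at least $2$. One that vanishes on $N_0$ is a derivation of $A$, and therefore satisfies $d(a)(b-1)=d(b)(a-1)$ for all $a,b\in A$. It is determined by its value at one fixed $a\ne1$. Hence those vanishing on $N_0$ form a submodule of rank at most $1$, which proves (1).

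\smallskip
(2) \emph{We have $d(u^g)=d(u)$ for all $u\in N_0$ and $g\in N$.}
For $m\ge1$, let $A^m$ be the subgroup of $m$th powers, and let $d_m$ be the composite of $d$ with $\ZZ A\to\ZZ[A/A^m]$. A nonzero element of $\ZZ A$ has nonzero image for some $m$, so it suffices to prove (2) for each $d_m$.

The derivation $d_m$ defines a homomorphism from $\Lambda$ to the torsion-free virtually abelian group $A\ltimes\ZZ[A/A^m]$, with kernel $\{u\in N_0: d_m(u)=0\}$. Let $L$ be the intersection of the finitely many $\Gamma$-conjugates of this kernel. Then $\Lambda/L$ is torsion-free and virtually abelian. Let $M/L$ be the largest finite normal subgroup of $\Gamma/L$. Then $M\cap\Lambda=L$. Also $M\le N$, since the image of $M$ in $Q$ is finite and normal. Thus $M\in\NN(\Gamma)$, and the choice of $N$ gives $N=MN_0$.

The restriction of $d_m$ to $N_0$ is a homomorphism to an abelian group, so it is invariant under conjugation by $N_0$. It is invariant under $M$ because $[N_0,M]\le \Lambda\cap M=L$. This proves (2).

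\smallskip
(3) Regard $d$ as a derivation into $\ZZ Q$, and let $D:\Gamma\to\ZZ Q$ represent the corestriction of its class in $H^1(\Lambda,\ZZ Q)$. Since $\Lambda$ is normal, corestriction followed by restriction is the sum of the conjugation maps over a transversal $R$ for $\Lambda$ in $\Gamma$ \cite[III.9.5]{Br}. Inner derivations vanish on $N_0$, so
\[
D(u)=\sum_{g\in R}d(gug^{-1})\,\bar g\qquad(u\in N_0).
\]
The term indexed by $g$ is supported on the coset $A\bar g$, which equals $A$ exactly when $g\in\Lambda N$. Choose the representatives of these cosets of $\Lambda$ in $N$. By (2), the part of $D(u)$ supported on $A$ is $|N:N_0|\,d(u)$. By (1), it is nonzero for some $u\in N_0$.
\end{proof}

The element $x$ in the next lemma is chosen as in the proof of \cite[Theorem 1]{TV}.

\begin{lem}\label{lem:pair}
Let $r\ge5$ be a prime and let $T=\PSL_2(2^r)$. There are elements $x,y\in T$ of prime orders greater than $r$ such that any element of order $|x|$ and any element of order $|y|$ together generate $T$.
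\end{lem}

\begin{proof}
Let $|x|$ be a primitive prime divisor of $2^{2r}-1$, which exists by Zsigmondy's theorem, and let $|y|$ be a prime divisor of $2^r-1$. Both primes are congruent to $1$ modulo $r$. By Dickson's theorem \cite[II.8.27]{Hu}, the maximal subgroups of $T$ have orders $2^r(2^r-1)$, $2(2^r-1)$ and $2(2^r+1)$. Only the last of these is divisible by $|x|$, and it is not divisible by $|y|$.
\end{proof}

\begin{lem}\label{lem:U}
Let $Q$ be crystallographic, and let $Y\subseteq Q$ and $E\subseteq Q\setminus\{1\}$ be finite, with $Y\neq\emptyset$. There is a subset $U\subseteq Q$ of size $3$ such that
\begin{itemize}
\item[\rm(1)] $U\cap Ue=\emptyset$ for all $e\in E$, and the sets $Uv$ with $v\in Y$ are pairwise disjoint;
\item[\rm(2)] if $g\in Q$ and $gUY=UY$, then $g=1$.
\end{itemize}
\end{lem}

\begin{proof}
Condition (1) says that $u^{-1}u'$ avoids a certain finite set whenever $u,u'\in U$ are distinct. Fix a set $U_0$ of size $2$ satisfying (1). We look for $U$ of the form $U_0\cup\{u\}$. Let $\Psi$ be the finite set of nontrivial elements of finite order in $(U_0Y)(U_0Y)^{-1}$. For all $u$ outside a finite set, $U$ has size $3$ and satisfies (1), and $\Psi uY\cap U_0Y=\emptyset$.

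Take such a $u$, and suppose that $gUY=UY$ with $g\ne1$. Then $g$ has finite order. As $|U_0Y|=2|Y|>|uY|$, the set $gU_0Y$ meets $U_0Y$, so $g\in\Psi$. Hence $guY\subseteq uY$, and $g^u\in YY^{-1}$. For each $g\in\Psi$, this last condition confines $u$ to finitely many cosets of $C_Q(g)$, which has infinite index by Lemma \ref{lem:cryst}. All unsuitable $u$ therefore lie in finitely many cosets of subgroups of infinite index. By B.\,H.~Neumann's lemma \cite{Ne}, such cosets cannot cover $Q$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:wreath2}}]
The group $\Gamma$ is finitely presented, since a subgroup of finite index is. Take $N$ and $D$ from Lemma \ref{lem:derivation}, put $Q=\Gamma/N$, and let $\varphi:\Gamma\to\la t\ra\wr Q$ be the homomorphism defined by $D$, where $\la t\ra\cong\ZZ$. There is $\delta\in N$ with
\begin{equation}\label{eq:delta}
\varphi(\delta)=\prod_{v\in Y}(t^v)^{n_v},
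\end{equation}
where $Y\subseteq Q$ is finite and nonempty and the $n_v$ are nonzero integers. Choose a prime $r\ge5$ greater than every $|n_v|$, and take $T,x,y$ from Lemma \ref{lem:pair}.

\smallskip
(1) \emph{A homomorphism to $T\wr Q$.} By Lemma \ref{lem:lift}, we can choose $E$ so that $\varphi$ lifts to $\varphi_E:\Gamma\to W_E(\la t\ra,Q)$ and $\varphi_E(\delta)$ is the product in \eqref{eq:delta}, taken in some fixed order. Take $U$ from Lemma \ref{lem:U}. Let $s$ be an element of the base group of $T\wr Q$ with support $U$ and with values $x,y,y$ there. For $e\in E$, the elements $s$ and $s^e$ have disjoint supports, so they commute. Hence $t\mapsto s$ and the identity on $Q$ define a homomorphism $W_E(\la t\ra,Q)\to T\wr Q$.

Let $J$ be the image of $\Gamma$ under the composite map, and let $B$ be the intersection of $J$ with the base group. Then $J$ maps onto $Q$. The image $b$ of $\delta$ lies in $B$, has support $UY$, and takes the value $s(u)^{n_v}$ at $uv$. In particular, $b$ has a value of order $|x|$ and a value of order $|y|$.

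\smallskip
(2) \emph{The group $B$ projects onto $T$ in every coordinate.} Conjugation by $J$ permutes the coordinates transitively and preserves the orders of values. So each projection of $B$ contains elements of orders $|x|$ and $|y|$, and Lemma \ref{lem:pair} applies.

\smallskip
(3) \emph{We have $J=T\wr Q$.} Choose $1\ne c\in B$ whose support $Z$ has least possible size. After conjugating in $J$, we may assume that $1\in Z$.

Let $b'\in B$ with $b'(1)\ne1$. The $T$-conjugates of $c(1)$ generate $T$, so by (2) there is a $B$-conjugate $c'$ of $c$ with $[c'(1),b'(1)]\ne1$. Now $[c',b']$ is a nontrivial element of $B$ supported in $Z\cap\supp(b')$. Thus $Z\subseteq\supp(b')$.

For each $w\in UY$, apply this to a $J$-conjugate $b'$ of $b$ with support $UYw^{-1}$. We obtain $ZUY\subseteq UY$, so $Z=\{1\}$ by Lemma \ref{lem:U}(2). Hence $B\cap T\ne1$. This subgroup is normal in $T$ by (2), so $T\le B$. It follows that $J$ contains the base group, and (3) is proved.

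\smallskip
(4) \emph{Passing to the free product.} Let $P=T_1*T_2*T_3$, where $\tau\mapsto\tau_i$ is an isomorphism $T\to T_i$. By (3) and Lemma \ref{lem:lift}, the map $\Gamma\to Q$ lifts to an epimorphism $\Gamma\to W_{E'}(T,Q)$ for some finite $E'$. Choose $z\in Q$ of infinite order. Replacing $z$ by a power, we may assume that $\la z\ra\cap E'=\emptyset$. Put $u_j=z^{2^j}$ and $U'=\{u_1,\dots,u_6\}$, and define a homomorphism $\theta$ from $T$ to the base group of $P\wr Q$ by
\[
\theta(\tau)=\prod_{i=1}^3\tau_i^{\,u_{2i-1}}\,\tau_i^{\,u_{2i}} .
\]
Since $U'\cap U'e=\emptyset$ for $e\in E'$, the map $\theta$ and the identity on $Q$ define a homomorphism $W_{E'}(T,Q)\to P\wr Q$.

Let $v_i=u_{2i-1}^{-1}u_{2i}$. The differences $2^j-2^k$ with $j\ne k$ are all distinct, so $U'\cap U'v_i=\{u_{2i}\}$. Therefore
\[
[\theta(\sigma),\theta(\tau)^{v_i}]=[\sigma_i,\tau_i]^{u_{2i}}\qquad(\sigma,\tau\in T).
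\]
As $T$ is perfect, the image contains $T_i^{u_{2i}}$ for $i=1,2,3$. It also contains $Q$, so it is $P\wr Q$.
\end{proof}

\section{Alternating and classical quotients}\label{sec:classical}

Let $V$ be a finite vector space, either with no form (the linear case) or with a nondegenerate alternating, hermitian or quadratic form. In the quadratic case, the associated bilinear form is required to be nondegenerate. This loses nothing, since $\Omega_{2n+1}(q)\cong\Sp_{2n}(q)$ for even $q$. Write $\Cl(V)$ for the derived subgroup of the isometry group of $V$.

We use this notation only when $\dim V\ge4$ in the linear case, and when the Witt index is at least $4$ otherwise. Then $\Cl(V)$ is the quasisimple group $\SL(V)$, $\Sp(V)$, $\SU(V)$ or $\Omega(V)$, and its center consists of scalars; see \cite{Ta}. It is generated by two elements, because its simple quotient is \cite{St}.

In the linear case, an orthogonal sum means a direct sum. If $V=V'\perp V''$, we regard $\Cl(V')$ as the subgroup of $\Cl(V)$ obtained by letting it act trivially on $V''$. The \emph{degree} of $\Cl(V)$ is $\dim V$, and that of $\Alt(n)$ is $n$. For $h\in\Cl(V)$, let $\kappa(h)$ be the largest dimension of an eigenspace of $h$ over the algebraic closure, divided by $\dim V$.

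The main result of this section is the following. Its last assertion is needed only for Theorem \ref{th:beauville}.

\begin{thm}\label{th:construction}
Let $T$ be a nonabelian finite simple group, let $P=T*T*T$, and let $Q$ be crystallographic. Let $\Gamma$ be a finitely presented group with an epimorphism $\varphi:\Gamma\to P\wr Q$. Let $\mathcal F$ be a finite set of elements of prime order in $\Gamma$ with nontrivial images in $Q$, and let $0<\eta<1$.

Then there are $n_1$ and $0<\varepsilon<1$ such that every group $G=\Alt(n)$ or $\Cl(V)$ of degree at least $n_1$ admits an epimorphism $\rho:\Gamma\to G$. If $G=\Cl(V)$, then $\rho$ can be chosen so that every $g\in\mathcal F$, of order $p$ say, satisfies
\begin{equation}\label{eq:kappa}
\frac1p+\varepsilon\Bigl(1-\frac1p\Bigr)\le\kappa(\rho(g))\le\frac1p+\eta\Bigl(1-\frac1p\Bigr).
\end{equation}
\end{thm}

We first construct suitable permutation representations of $Q$ of every large degree.

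\begin{lem}\label{lem:sets}
Let $Q$ be crystallographic, let $\Phi\subseteq Q\setminus\{1\}$ be finite, and let $\eta>0$. There are integers $m_0,n_0\ge5$ such that, for every $n\ge n_0$, the group $Q$ has an action on $n$ points with the following properties.
\begin{itemize}
\item[\rm(1)] Every element acts as an even permutation, and every orbit has size at most $m_0$.
\item[\rm(2)] Every orbit contains a point that is moved by all elements of $\Phi$.
\item[\rm(3)] Every nontrivial element of finite order fixes at least $n/m_0$ and at most $\eta n$ points.
\end{itemize}
\end{lem}

\begin{proof}
Take $A$ from Lemma \ref{lem:cryst}. Let $\ell$ be a prime greater than $|Q:A|$, $|\Phi|$ and $1/\eta$, and so large that $\Phi\cap A^\ell=\emptyset$ and the finite group $Q/A$ acts faithfully on $X=A/A^\ell$. By the Schur--Zassenhaus theorem, $Q/A^\ell$ splits over $X$. So $Q$ acts transitively on the vector space $X$ by affine maps, with kernel $A^\ell$.

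An element outside $A^\ell$ fixes at most $|X|/\ell$ points. Hence some point of $X$ is moved by all elements of $\Phi$. An element of finite order has order prime to $\ell$, so it fixes the average of any one of its orbits.

Now let $Q$ act diagonally on $X\times X$. A permutation $(g,g)=(g,1)(1,g)$ is even, because its two factors have the same sign. Each orbit projects onto $X$, so (2) holds for $X\times X$. A nontrivial element of finite order fixes at least one point and at most $\eta|X|^2$ points.

Two different primes $\ell$ give two such sets $X\times X$, of coprime sizes. Let $m_0$ be the larger size. Every sufficiently large $n$ is the size of a disjoint union of copies of these two sets, and such a union satisfies (1)--(3).
\end{proof}

\begin{lem}\label{lem:three}
Let $H$ be a perfect group generated by two elements, and let $T$ be a finite group with $|T|\ge3$. Then $H\wr T$ is generated by three conjugates of $T$.
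\end{lem}

\begin{proof}
Let $H=\la h_1,h_2\ra$ and $J=\la T,T^{h_1},T^{h_2}\ra$. Choose distinct nontrivial $\sigma_1,\sigma_2\in T$. Then $J$ contains the elements $b_i=h_i^{-1}h_i^{\sigma_i}=(\sigma_i^{-1})^{h_i}\sigma_i$. Their supports meet only in $1$, so $[b_1,b_2]=[h_1^{-1},h_2^{-1}]\in J\cap H$. Moreover, $b_i$ acts on $H$ as $h_i^{-1}$ does, so $J\cap H$ is normal in $H$. The quotient is abelian, and hence trivial. Thus $J$ contains both $H$ and $T$.
\end{proof}

\begin{lem}\label{lem:generation}
Let $V=V_*\perp V_1\perp\dots\perp V_m$ with $m\ge1$. Suppose that $V_*$ has dimension $4$ in the linear case, and is an orthogonal sum of four hyperbolic planes otherwise. Then the subgroups $\Cl(V_*\perp V_j)$ generate $\Cl(V)$.
\end{lem}

\begin{proof}
Let $J$ be the subgroup they generate. In the linear case, choose a basis adapted to the decomposition, with its first vector in $V_*$. Then $J$ contains all elementary matrices with off-diagonal entry in the first row or column, and these generate $\SL(V)$.

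In the other cases, let $(e,f)$ be a hyperbolic pair in $V_*$. Let $R_e$ be the unipotent radical of the stabilizer of $\la e\ra$ in $\Cl(V)$. It consists of the isometries that fix $e$ and act trivially on $e^\perp/\la e\ra$. Sending $g$ to the component of $fg$ in $\la e,f\ra^\perp$ gives an epimorphism from $R_e$ to the additive group of $\la e,f\ra^\perp$. Its kernel consists of transvections with center $\la e\ra$ and lies in $\Cl(V_*)$; in the quadratic case the kernel is trivial.

The same description applies in each $V_*\perp V_j$. So $J\cap R_e$ contains the kernel and maps onto $\la e,f\ra^\perp$, whence $R_e\le J$. Similarly $R_f\le J$. The subgroup $\la R_e,R_f\ra$ is normalized by the common Levi complement of the stabilizers of $\la e\ra$ and $\la f\ra$, and hence by both stabilizers. These are distinct maximal subgroups of $\Cl(V)$. So $\la R_e,R_f\ra$ is a noncentral normal subgroup of the quasisimple group $\Cl(V)$, and $J=\Cl(V)$.
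\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:construction}}]
(1) \emph{Choices that do not depend on $G$.} Let $g\in\mathcal F$ have order $p$ and image $\bar g\in Q$. The element $\bar g$ permutes the coordinates of the base group in cycles of length $p$. Since $\varphi(g)^p=1$, the product of the entries of $\varphi(g)$ around each cycle is trivial. Hence $\varphi(g)$ is conjugate to $\bar g$ by an element of the base group. By Lemma \ref{lem:lift}, we can fix a finite set $E=E^{-1}\subseteq Q\setminus\{1\}$ and an epimorphism
\[
\varphi_E:\Gamma\to W_E(P,Q)
\]
such that $\varphi_E(g)$ is conjugate to $\bar g$ for every $g\in\mathcal F$.

Put $E_1=E\cup\{1\}$. As $Q$ is infinite, it is generated by $Q\setminus E_1$. Choose generators $v_1,\dots,v_s$ of $Q$ outside $E_1$, and put $F=\{1,v_1,\dots,v_s\}$. Choose elements $w_\tau\in Q$, for $\tau\in T$, such that the sets $w_\tau FE_1$ are pairwise disjoint. Let $\Theta$ be the union of these sets, and put $\Phi=\Theta\Theta^{-1}\setminus\{1\}$. Take $m_0,n_0$ from Lemma \ref{lem:sets}, put $\varepsilon=1/m_0$, and fix $a\ge n_0$ with $a\equiv1\pmod4$.

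\smallskip
(2) \emph{An action of $Q$.} Let $G$ have large degree. If $G=\Alt(n)$, let $\Omega_0=\emptyset$ and let $\Omega_1$ be the natural set of size $n$. If $G=\Cl(V)$, we write
\[
V=\mathop{\perp}_{\omega\in\Omega_0\sqcup\Omega_1}V_\omega
\]
as follows. In the linear case, $\Omega_0=\emptyset$ and every $V_\omega$ has dimension $1$. Otherwise $V_\omega$ is a hyperbolic plane for $\omega\in\Omega_1$. Let $V_{\rm an}$ be the anisotropic part of $V$, which has dimension at most $2$. If $V_{\rm an}=0$, take $\Omega_0=\emptyset$. If not, take $|\Omega_0|=a$ and $V_\omega\cong V_{\rm an}$ for $\omega\in\Omega_0$. This is possible because, over a finite field, an orthogonal sum of four copies of $V_{\rm an}$ is hyperbolic.

Put $\Omega=\Omega_0\sqcup\Omega_1$. We choose $n_1$ so that always $|\Omega_1|\ge\max\{n_0,(s+5)m_0\}$. This choice does not depend on the field. After identifying the summands indexed by each $\Omega_i$ with one another, the group $\Alt(\Omega_0)\times\Alt(\Omega_1)$ acts on $V$ by permuting summands. It is perfect, so it lies in $G$. For $\Delta\subseteq\Omega$ with $|\Delta\cap\Omega_1|\ge4$, let $G(\Delta)\le G$ denote $\Alt(\Delta)$ or $\Cl(\perp_{\omega\in\Delta}V_\omega)$, as appropriate.

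Let $Q$ act on each nonempty $\Omega_i$ as in Lemma \ref{lem:sets}. This gives a homomorphism $Q\to G$, and $G(\Delta)^v=G(\Delta v)$ for $v\in Q$.

\smallskip
(3) \emph{An action of $P$.} Number the $Q$-orbits on $\Omega$ so that the first $s+5$ lie in $\Omega_1$. In the $j$th orbit choose a point $\alpha_j$ moved by all elements of $\Phi$. The map $v\mapsto\alpha_jv$ is then injective on $\Theta$. Put $F_j=\{1,v_j\}$ for $j\le s$ and $F_j=\{1\}$ for $j>s$, and define
\[
S_\tau=\bigcup_j\alpha_jw_\tau F_j\quad(\tau\in T),\qquad S=\bigcup_{\tau\in T}S_\tau .
\]
The sets $S_\tau$ are pairwise disjoint, and each of them meets every orbit. Moreover,
\begin{equation}\label{eq:separated}
S\cap Se=\emptyset\qquad\text{for all }e\in E.
\end{equation}
Indeed, suppose that $\alpha_jw_\sigma fe=\alpha_jw_\tau f'$ with $f,f'\in F_j$. Then $w_\sigma fe=w_\tau f'$, so $\sigma=\tau$ and $e=f^{-1}f'$. Thus $e$ is $1$ or $v_j^{\pm1}$, and none of these lies in $E$.

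Let $\tau\in T$ act on $\Omega$ by sending $\alpha_jw_\sigma f$ to $\alpha_jw_{\sigma\tau}f$ and fixing all points outside $S$. Since $T$ is perfect, this embeds $T$ in $\Alt(\Omega_0)\times\Alt(\Omega_1)\le G$. Put $H=G(S_1)$, where $1$ is the identity of $T$. The conjugates $H^\tau=G(S_\tau)$ commute with one another, so we obtain a homomorphism $H\wr T\to G$. The group $H$ is perfect and generated by two elements. By Lemma \ref{lem:three}, there is therefore a homomorphism $P\to G$ with image $\la H,T\ra$.

This image acts only on the points, or summands, indexed by $S$. By \eqref{eq:separated}, it commutes with its conjugate under each $e\in E$. So our homomorphisms from $P$ and $Q$ define a homomorphism $W_E(P,Q)\to G$. Let $\rho$ be its composite with $\varphi_E$. As $\varphi_E$ is onto, $\rho(\Gamma)$ contains
\[
J=\la H^v:v\in Q\ra=\la G(S_1v):v\in Q\ra .
\]

\smallskip
(4) \emph{We have $J=G$.} Put $\Delta=S_1\cap\Omega_1$. Then $|\Delta|\ge5$, so $\Alt(\Delta)\le H$, and $J$ contains $\Alt(\Delta v)$ for all $v\in Q$. The sets $\Delta v$ cover $\Omega_1$. For $j\le s$, the point $\alpha_jw_1v_j$ lies in $\Delta\cap\Delta v_j$, so $\Delta v$ meets $\Delta v_jv$ for every $v\in Q$. Since the $v_j$ generate $Q$, the groups $\Alt(\Delta v)$ generate a transitive group on $\Omega_1$. A transitive group generated by $3$-cycles is alternating, so $\Alt(\Omega_1)\le J$. This settles the case $G=\Alt(n)$.

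Let $G=\Cl(V)$, and fix $\Delta_*\subseteq\Omega_1$ of size $4$. Any $\omega\in\Omega\setminus\Delta_*$ lies in some $S_1v$, and this set contains four further points of $\Omega_1$. Some element of $\Alt(\Omega_1)$ fixes $\omega$ and maps these four points onto $\Delta_*$. Hence $G(\Delta_*\cup\{\omega\})\le J$. Lemma \ref{lem:generation} now gives $J=G$.

\smallskip
(5) \emph{The elements of $\mathcal F$.} Let $G=\Cl(V)$, and let $g\in\mathcal F$ have order $p$. By (1), $\rho(g)$ is conjugate to the permutation of the summands $V_\omega$ induced by $\bar g$. A cycle of $\bar g$ through $\omega$ contributes exactly $\dim V_\omega$ to the dimension of the fixed space, and at most $\dim V_\omega$ to that of any other eigenspace. This holds in every characteristic. Hence
\[
\kappa(\rho(g))=\frac1p+\pi\Bigl(1-\frac1p\Bigr),\qquad\text{where}\quad
\pi=\frac1{\dim V}\sum_{\omega\bar g=\omega}\dim V_\omega .
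\]
Applying Lemma \ref{lem:sets}(3) to each nonempty $\Omega_i$, we get $\varepsilon\le\pi\le\eta$. This is \eqref{eq:kappa}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:deficiency}}]
The group $\Gamma$ is finitely presented. Apply Theorem \ref{th:wreath2}, and then Theorem \ref{th:construction} with $\mathcal F=\emptyset$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:fuchsian}}]
A Fuchsian group has a torsion-free orientation-preserving subgroup of finite index. This subgroup is either free of finite rank at least $2$, or the fundamental group of a closed orientable surface of genus at least $2$. In both cases it has deficiency at least two, so Theorem \ref{th:deficiency} applies.
\end{proof}

\section{Applications to Beauville structures and presentations}\label{sec:applications}

To separate the two pairs in a Beauville structure, we use the fact that $\kappa$ is unchanged by conjugation and by multiplication by scalars.

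\begin{proof}[\textbf{Proof of Theorem \ref{th:beauville}}]
For $i=1,2$, write $\tau_i=(a_i,b_i,c_i)$ and let
\[
\Gamma_i=\la x_i,y_i\mid x_i^{a_i},\,y_i^{b_i},\,(x_iy_i)^{c_i}\ra .
\]
This is a cocompact Fuchsian group in which $(x_i,y_i)$ has type $\tau_i$. Let $\mathcal F_i$ be the set of elements of prime order in $\la x_i\ra\cup\la y_i\ra\cup\la x_iy_i\ra$.

Let $\Lambda_i$ be a torsion-free normal subgroup of finite index in $\Gamma_i$. Then $\Gamma_i/\Lambda_i$ is a group of automorphisms of a compact Riemann surface of genus at least $2$. By a theorem of Hurwitz \cite[V.3]{FK}, it acts faithfully on the first homology group $\Lambda_i/[\Lambda_i,\Lambda_i]$. A finite normal subgroup of $\Gamma_i/[\Lambda_i,\Lambda_i]$ centralizes this torsion-free normal subgroup, so it lies in it and is trivial. Thus $[\Lambda_i,\Lambda_i]\in\NN(\Gamma_i)$.

Apply Theorem \ref{th:wreath2} with $N_1=[\Lambda_i,\Lambda_i]$. The resulting subgroup $N$ is torsion-free, so Theorem \ref{th:construction} applies to $\Gamma_i$ and $\mathcal F_i$. Use it first for $\Gamma_1$ with $\eta=1/2$, and let $\varepsilon_1$ be the constant obtained. Then use it for $\Gamma_2$ with $\eta=\varepsilon_1/2$. For every $G=\Cl(V)$ of large enough degree, we get epimorphisms $\rho_i:\Gamma_i\to G$.

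By \eqref{eq:kappa}, we have $\kappa(\rho_i(g))<1$ for $g\in\mathcal F_i$, so $\rho_i(g)$ is not a scalar. Hence the image of $(x_i,y_i)$ in $G/Z(G)$ is a generating pair of type exactly $\tau_i$.

Suppose that these two pairs do not form a Beauville structure. Then their sets $\Sigma$ share an element of some prime order $p$. So there are $g_i\in\mathcal F_i$ of order $p$ such that $\rho_1(g_1)$ is conjugate to a scalar multiple of $\rho_2(g_2)$. However, \eqref{eq:kappa} gives
\[
\kappa(\rho_2(g_2))\le\frac1p+\frac{\varepsilon_1}2\Bigl(1-\frac1p\Bigr)<\frac1p+\varepsilon_1\Bigl(1-\frac1p\Bigr)\le\kappa(\rho_1(g_1)),
\]
a contradiction.
\end{proof}

Corollary \ref{cor:hurwitz} is a special case of Theorem \ref{th:beauville}.

\begin{proof}[\textbf{Proof of Corollary \ref{cor:presentations}}]
Each group in question has the form
\[
\Gamma=\la x_1,\dots,x_k\mid w_1^{m_1},\dots,w_l^{m_l}\ra\qquad\text{with}\quad\sum_i\frac1{m_i}<k-1 .
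\]
It also has a finite quotient in which each $w_i$ has order exactly $m_i$. In case (i), this holds because $w$ has order $m$ in $\Gamma$ and $\Gamma$ is virtually torsion-free \cite{FKS}. In case (ii), there is a homomorphism to $\PSL_2(\mathbb C)$ under which $x,y,w$ have orders $a,b,c$ \cite{BMS}, and finitely generated linear groups are residually finite.

Let $j$ be the order of this finite quotient. The Reidemeister--Schreier presentation of the kernel has $j(k-1)+1$ generators. The $j$ relators arising from $w_i^{m_i}$ fall into $j/m_i$ sets of mutually conjugate relators, and one from each set suffices. The number of generators then exceeds the number of relators by the integer
\[
1+j\Bigl(k-1-\sum_i\frac1{m_i}\Bigr)>1 .
\]
So Theorem \ref{th:deficiency} applies.
\end{proof}

\section{The number of quotients}\label{sec:number}

A group with $k$ generators has at most $|G|^k$ normal subgroups with quotient isomorphic to a given finite group $G$. Our construction gives a lower bound of the same shape. Here we use the theorems of Dixon \cite{Di} and of Kantor and Lubotzky \cite{KL}: two random elements generate an alternating or simple classical group with probability tending to $1$ as its order tends to infinity. The second of these relies on the classification of finite simple groups.

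\begin{thm}\label{th:number}
Let $\Gamma$ have a finite index subgroup of deficiency at least two. There is $c>0$ with the following property. If $\overline G$ is an alternating group of sufficiently large degree, or a finite simple classical group of sufficiently large rank, then $\Gamma$ has at least $|\overline G|^c$ normal subgroups with quotient isomorphic to $\overline G$.
\end{thm}

\begin{proof}
By Theorem \ref{th:wreath2}, we may use the notation of the proof of Theorem \ref{th:construction}, with $\overline G=G/Z(G)$. Put $\overline H=H/Z(H)$. The set $S_1$ meets every orbit, so $|S_1\cap\Omega_1|\ge|\Omega_1|/m_0$. Thus the degree of $H$ is at least a fixed positive multiple of that of $G$. The order formulas give $|\overline H|\ge|\overline G|^{2c}$ for some $c>0$ depending only on $\Gamma$.

Let $m$ be the number of orbits of $\operatorname{Aut}(\overline H)$ on generating pairs of $\overline H$. When the degree is large, \cite{Di,KL} give
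\[
m\ge\frac{|\overline H|}{2\,|\operatorname{Out}(\overline H)|}\ge|\overline H|^{1/2}\ge|\overline G|^c .
\]
By Hall's theorem \cite{Ha}, the direct power $\overline H^{\,m}$ is generated by two elements. So is its perfect central extension $H^m$.

Now repeat step (3) of that proof in $G^m$, with $H^m$ in place of $H$ and with $Q$ and $T$ mapped diagonally. The image of the resulting homomorphism $\Gamma\to G^m$ contains all $Q$-conjugates of $H$ in each direct factor. By step (4) it is $G^m$. The kernels of the $m$ projections onto $\overline G$ are distinct.
\end{proof}

\begin{rem}
We close with three comments on the scope of the results.
\begin{enumerate}
\item Some bound on the rank is necessary in Theorem \ref{th:fuchsian}. For example, $\PSL_2(q)$ is not a Hurwitz group when $7$ does not divide its order. We have not tried to estimate $f(\Gamma)$.
\item In Theorem \ref{th:deficiency}, it is not enough to assume that a subgroup of finite index maps onto the free group $F_2$. The group $F_2\wr C_2$ has such a subgroup but has no nonabelian simple quotient. Indeed, the images of the two copies of $F_2$ would be conjugate, commuting normal subgroups that generate the quotient.
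\item Step (4) of the proof of Theorem \ref{th:wreath2} works for every nonabelian finite simple group $T$. So the conclusion of Theorem \ref{th:deficiency} holds for every finitely presented group that maps onto $T\wr Q$ with $Q$ crystallographic, for instance onto $\Alt(5)\wr\ZZ$.
\end{enumerate}
\end{rem}

Lattices in higher dimensions do not satisfy the hypothesis of Theorem \ref{th:deficiency}, which suggests the following question.

\begin{problem}
Does the fundamental group of a closed hyperbolic $3$-manifold map onto every finite simple classical group of sufficiently large rank?
\end{problem}

\end{document}
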